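\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\del}{\partial}
\newcommand{\Ua}{\mathrm U}
\newcommand{\Sa}{\mathrm S}
\newcommand{\A}{\mathcal A}
\newcommand{\Vir}{\mathrm{Vir}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
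\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}

\title{The Virasoro enveloping algebra is Noetherian up to negligible modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Vir$ be the Virasoro algebra and let $\A_c=\Ua(\Vir)/(z-c)$. By a theorem of Sierra and Walton, $\A_c$ is not Noetherian. Call a module \emph{negligible} if the growth of each finitely generated submodule, divided by the growth of $\A_c$, decays faster than every power. We prove that every left ideal of $\A_c$ is finitely generated up to a negligible module, and that modulo negligible modules $\A_c$ has Krull dimension at most $3$. The reason is a gap theorem: a characteristic variety has codimension $0,1,2,3$ or $\infty$. We also show that the coisotropic subvarieties of $\Vir^*$ satisfy the descending chain condition. These results hold, with a suitable bound in place of $3$, for all infinite-dimensional Lie algebras of vector fields on smooth affine curves.

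As an application, the quotient division ring of $\A_c$ stays Noetherian under every extension of the base field, and its subfields are finitely generated of transcendence degree at most $3$. We also classify the embeddings $\A_c\to\A_{c'}$. For $c\neq0$, every endomorphism of $\A_c$ is an automorphism.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Kirillov's orbit method predicts that the ideals of an enveloping algebra $\Ua(\g)$ are governed by the Poisson geometry of $\g^*$. Two-sided ideals should correspond to unions of coadjoint orbits. A left ideal $I$ leaves a weaker trace: the ideal $J=\gr I$ of $\Sa(\g)$ is \emph{involutive}, that is, $\{J,J\}\subseteq J$. So left ideals should correspond to coisotropic subvarieties. For finite-dimensional $\g$, this second half of the dictionary rests on Gabber's theorem \cite{Gab81}.

Let $W=\kk[t,t^{-1}]\del$ be the Witt algebra, with basis $e_n=t^{n+1}\del$, and let $\Vir=W\oplus\kk z$ be the Virasoro algebra. With the cocycle of \cite{Pha25}, its bracket is
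\[
[e_m,e_n]=(n-m)e_{m+n}+2(m^3-m)\delta_{m+n,0}\,z .
\]
Put $\A_c=\Ua(\Vir)/(z-c)$, so that $\A_0=\Ua(W)$. Here the two-sided half of the dictionary is well developed. Proper quotients of $\A_c$ have polynomial growth \cite{IS20}. Radical Poisson ideals of $\Sa(W)$ satisfy the ascending chain condition (ACC) \cite{LS23}, and the Poisson primitive ideals are classified \cite{PS23}. Pham \cite{Pha25} quantized them to primitive ideals of $\Ua(W)$, and proved ACC on two-sided ideals for the images of his orbit homomorphisms \cite{Pha26}. Pham and Tan \cite{PT26} showed that $\A_c$ is simple for $c\ne0$.

Annihilators carry no information about faithful modules, and for $c\neq0$ every nonzero module is faithful. To go further one has to study one-sided ideals, and the known results about these are mostly negative. Sierra and Walton \cite{SW14} proved that $\Ua(W)$ is not Noetherian, and conjectured that the same is true for every infinite-dimensional Lie algebra. Their theorem now covers all infinite-dimensional Lie algebras of vector fields on curves \cite{Buz23,BI26}, and the image of the first orbit homomorphism is not even coherent \cite{ST26}.

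In this paper we prove a positive theorem about all one-sided ideals. Filter $U=\A_c$ by giving $e_n$ degree $|n|+1$, and let $U_n$ be the $n$-th term. Its dimension is the number of pairs of partitions of total size $n$. Call a module $M$ \emph{negligible} if
\[
\dim U_nM_0/\dim U_n=O(n^{-r})
\]
for every finite-dimensional subspace $M_0\subseteq M$ and every $r$.

\begin{theorem}[Lemma~\ref{lem:serre} and Theorem~\ref{theo:main}]\label{theo:A}
Let $c\in\kk$. Negligible $\A_c$-modules form a Serre subcategory. Every left ideal $I$ of $\A_c$ contains a finitely generated left ideal $I_0$ such that $I/I_0$ is negligible. In the quotient category, every finitely generated module is Noetherian of Krull dimension at most $3$.
\end{theorem}

On the exponential scale this is best possible. For every $\epsilon>0$ there is an infinite ascending chain of left ideals in which every factor grows at least as fast as $(\dim U_n)^{1-\epsilon}$ (Proposition~\ref{prop:sharp}). Theorem~\ref{theo:A} comes from the following description of the growth of modules.

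\begin{theorem}[Theorem~\ref{theo:gap}]\label{theo:B}
Let $M$ be an $\A_c$-module generated by a finite-dimensional subspace $M_0$. Either $M$ is negligible, or there are $\kappa\in\{0,1,2,3\}$ and a positive integer $\mu$ such that
\[
\frac{\dim U_nM_0}{\dim U_n}\sim \mu\Big(\frac{\pi}{\sqrt{3n}}\Big)^{\kappa}.
\]
\end{theorem}

The integer $\kappa$ is the codimension of the characteristic variety, and all four values occur. Both theorems are false for the polynomial ring $\gr U$, over which every $\kappa\in\NN$ occurs. The difference lies in the Poisson bracket.

\begin{theorem}[Theorems~\ref{theo:height} and~\ref{theo:basis}]\label{theo:C}
An involutive prime ideal of $\Sa(W)$ has height at most $3$, or has infinite height. The radical involutive ideals of $\Sa(W)$, and those of $\Sa(\Vir)$, satisfy ACC.
\end{theorem}

The second statement contains both the Witt case of the Poisson basis theorem of Le\'on S\'anchez and Sierra \cite{LS23} and ACC on Lie subalgebras. The proof follows the highest variable through a Poisson bracket, an idea used for two-sided ideals in \cite{PS20,IS20,LS23}. There one may bracket with arbitrary elements of $W$. Here only brackets inside the ideal are available, as in the study of subalgebras in \cite{BI26}. To pass from Theorem~\ref{theo:C} to modules, we use the fact that a polynomial ring in infinitely many variables becomes Noetherian at each prime of finite height. Gabber's theorem applies at these primes, and a Tauberian estimate shows that they determine the growth of a module up to a negligible error.

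The birational form of the orbit method is the expectation of Gelfand and Kirillov \cite{GK66} that an enveloping division ring is a Weyl skew field. The generic coadjoint orbits of $\Vir$ are infinite-dimensional, so one might expect infinitely many independent commuting elements. We show that there are at most three.

\begin{theorem}[Theorem~\ref{theo:stable}, Corollaries~\ref{cor:subfields} and~\ref{cor:GK}]\label{theo:D}
Let $D$ be the quotient division ring of $\A_c$. For every field $K\supseteq\kk$, the ring $D\otimes K$ is Noetherian of Krull dimension at most $3$. Every subfield of a matrix ring over $D$ that contains $\kk$ is finitely generated over $\kk$, of transcendence degree at most $3$. The ring $D$ is not a Weyl skew field, in finitely or infinitely many variables.
\end{theorem}

The highest variable argument also gives the analogue for $\A_c$ of Dixmier's conjecture \cite{Dix68}. For Lie algebras of vector fields on curves, as opposed to their enveloping algebras, this question was treated in \cite{BI26}.

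\begin{theorem}[Theorem~\ref{theo:hom} and Corollary~\ref{cor:dixmier}]\label{theo:E}
Every injective homomorphism $\A_c\to\A_{c'}$ has the form
\[
e_n\mapsto d^{-1}\lambda^ne_{dn}+\delta_{n,0}(d^{-1}-d)c',\qquad \lambda\in\kk^\times,\quad d\in\ZZ\setminus\{0\},\quad c=dc'.
\]
For $c\neq0$, every endomorphism of $\A_c$ is an automorphism.
\end{theorem}

In the body of the paper, Theorems~\ref{theo:A}--\ref{theo:D} are proved for vector fields on any smooth affine curve. The bound $3$ is replaced by an explicit number, which is $1$ for a curve of positive genus with one point at infinity. We do not settle the Sierra--Walton conjecture. Nor do we describe the negligible modules, which include the highest weight modules and the local representations of \cite{Pha25}.

The paper is arranged as follows. Section~\ref{sec:background} introduces the algebras and collects the tools. Section~\ref{sec:involutive} proves Theorem~\ref{theo:C}. Sections~\ref{sec:growth} and~\ref{sec:acc} prove Theorems~\ref{theo:B} and~\ref{theo:A}. Section~\ref{sec:division} treats the division ring. In Section~\ref{sec:hom} we prove Theorem~\ref{theo:E} and pose some questions.

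\section{Background}\label{sec:background}

The field $\kk$ is algebraically closed of characteristic $0$. Sections~\ref{sec:background}--\ref{sec:acc} are valid over any field $K$ of characteristic $0$, and we will need them in that generality. Modules are left modules and homomorphisms are unital. We write $W_{\ge n}$ and $W_{\le n}$ for the spans of the $e_i$ with $i\ge n$ and $i\le n$.

\subsection{Lie algebras of curve type}

\begin{definition}\label{def:curve}
A Lie algebra $\g$ is \emph{of curve type with $s\geq1$ ends} if it has a filtration $\g=\bigcup_{n\ge0}\g_{\le n}$ with $[\g_{\le m},\g_{\le n}]\subseteq\g_{\le m+n}$ and $\dim\g_{\le0}<\infty$, together with injective linear maps
\[
\rho_n:\gr_n\g=\g_{\le n}/\g_{\le n-1}\longrightarrow K^s\qquad(n\ge1)
\]
which are bijective for large $n$ and satisfy
\[
\rho_{m+n}([x,y])=(n-m)\rho_m(x)\rho_n(y)\qquad(x\in\gr_m\g,\ y\in\gr_n\g).
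\]
The product in $K^s$ is taken coordinatewise. We put $h=s+\dim\g_{\le0}$.
\end{definition}

Passing to $\gr\g$ or extending the base field preserves this property and the numbers $s$ and $h$.

\begin{example}\label{ex:curve}
(1) For $W$, let $\g_{\le n}$ be spanned by the $e_i$ with $|i|\le n$, and put $\rho_n(ae_n+be_{-n})=(a,-b)$. Then $s=2$ and $h=3$. For $\Vir$, place $z$ in $\g_{\le0}$; then $h=4$.

(2) Let $C$ be a smooth affine curve over $\kk$ with points at infinity $p_1,\dots,p_s$, and let $t_i^{-1}$ be a uniformizer at $p_i$. Let $\g$ be a subalgebra of finite codimension in the Lie algebra of vector fields on $C$. Let $\g_{\le n}$ consist of the elements whose expansion at each $p_i$ lies in $t_i^{n+1}\kk[[t_i^{-1}]]\del_{t_i}$, and let $\rho_n$ record the coefficients of the $t_i^{n+1}\del_{t_i}$. By Riemann--Roch, $\g$ is of curve type. For the algebra of all vector fields, $h=\max(s,3)$ in genus $0$ and $h=s$ in positive genus. Thus $h=3$ for $W_{\ge-1}$. For $W_{\ge1}$ we have $h=1$.

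By \cite[Theorem 1.1]{BI26}, every infinite-dimensional Lie algebra of vector fields on a smooth affine curve is isomorphic to such a $\g$.
\end{example}

\begin{notation}\label{not:U}
From now on $\g$ is of curve type. We let $U=\Ua(\widehat\g)/(z-c)$, where $\widehat\g$ is a central extension of $\g$ by $Kz$ and $c\in K$. This includes $\Ua(\g)$ and $\A_c$. Choose a linear section $\g\to\widehat\g$, and filter $U$ by placing $\g_{\le n}$ in degree $n+1$. Then $[U_i,U_j]\subseteq U_{i+j-1}$. By the PBW theorem,
\[
S:=\gr U=\Sa(\gr\g)
\]
as a Poisson algebra, with $\gr_n\g$ in degree $n+1$. The symbol of $u\neq0$ is denoted by $\sigma(u)$. For a graded vector space $Y$, let $H_Y(n)=\sum_{i\le n}\dim Y_i$. We put $H(n)=H_S(n)=\dim U_n$ and $\gamma=s\pi^2/6$.
\end{notation}

\subsection{Polynomial rings in infinitely many variables}

Write $S=K[y_1,y_2,\dots]$ with the $y_i$ homogeneous. For an $S$-module $Y$, put
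\[
\codim Y=\inf\{\hgt\p: Y_\p\ne0\}\in\NN\cup\{\infty\}.
\]

\begin{lemma}\label{lem:comm}
Let $E$ be a finitely generated free $S$-module.
\begin{enumerate}
\item A prime $\p$ has finite height if and only if $\p=\p'S$ for a prime $\p'$ of some $K[y_1,\dots,y_m]$. In that case $\hgt\p=\hgt\p'$ and $S_\p$ is Noetherian.
\item A submodule $Z$ of a finitely presented module has a finite filtration whose factors are isomorphic to nonzero ideals of rings $S/\q_i$, with each $\q_i$ prime of finite height. The support of $Z$ is the set of primes containing some $\q_i$.
\item For every submodule $J\subseteq E$ and every $r\in\NN$, there is a finitely generated submodule $J_0\subseteq J$ with $\codim(J/J_0)>r$.
\item If $Y$ is a subquotient of $E$ and $\codim Y=\kappa<\infty$, then $Y_\p$ has finite length for every $\p$ of height $\kappa$, and is zero for all but finitely many such $\p$.
\end{enumerate}
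In the graded case, the filtration in {\rm(2)}, the $\q_i$ and $J_0$ may be taken to be graded.
\end{lemma}

\begin{proof}
(1) The primes $(\p\cap K[y_1,\dots,y_m])S$ form an ascending chain with union $\p$, and the chain stabilizes if $\hgt\p<\infty$. If $\p=\p'S$, then $S_\p$ is a localization of $K(y_{m+1},\dots)[y_1,\dots,y_m]$ at a prime of height $\hgt\p'$.

(2) A finitely presented module is extended from some $K[y_1,\dots,y_m]$. Extend a prime filtration, intersect it with $Z$, and omit the zero factors.

(3) Start with $J_0=0$. If $J_0$ is finitely generated and $J\ne J_0$, apply (2) to $J/J_0\subseteq E/J_0$. Each $J_{\q_i}$ is finitely generated by (1). So we may add finitely many elements to $J_0$ to make $J/J_0$ vanish at every $\q_i$. This increases $\codim(J/J_0)$, and we repeat the process.

(4) Write $Y=J'/J$, and choose $J_0\subseteq J$ as in (3) with $r=\kappa$. Then $Y$ and $J'/J_0$ agree at all primes of height at most $\kappa$. Now apply (1) and (2).
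\end{proof}

\subsection{The theorems of Gabber and Ingham}

\begin{theorem}[{\cite[Theorem II]{Gab81}}]\label{theo:gabber}
Let $B$ be a $\mathbb Q$-algebra with a central element $\varepsilon$ such that $\varepsilon^2=0$ and $\overline B=B/\varepsilon B$ is commutative and Noetherian. Let $N$ be a finitely generated $B$-module. Suppose that $\varepsilon$ induces isomorphisms $B/\varepsilon B\cong\varepsilon B$ and $N/\varepsilon N\cong\varepsilon N$. Then the radical of $\Ann_{\overline B}(N/\varepsilon N)$ is involutive for the bracket defined by $[a,b]=\varepsilon\{\bar a,\bar b\}$.
\end{theorem}

\begin{theorem}[{Ingham; see \cite[Theorem 1.1]{BJM}}]\label{theo:ingham}
Let $B(q)=\sum b_nq^n$ converge for $|q|<1$, with $b_n$ nonnegative and weakly increasing. Let $\lambda,\gamma>0$ and $\beta\in\mathbb R$. Suppose that $B(e^{-\zeta})\sim\lambda\zeta^\beta e^{\gamma/\zeta}$ as $\zeta\to0$ in each sector $|\operatorname{Im}\zeta|\le\Delta\operatorname{Re}\zeta$. Then
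\[
b_n\sim\frac{\lambda\,\gamma^{\beta/2+1/4}}{2\sqrt\pi\,n^{\beta/2+3/4}}\,e^{2\sqrt{\gamma n}}.
\]
\end{theorem}

We use this together with the classical estimate $P(e^{-\zeta})\sim\sqrt{\zeta/2\pi}\;e^{\pi^2/6\zeta}$ in such sectors, where $P(q)=\prod_{n\ge1}(1-q^n)^{-1}$.

\section{Involutive ideals}\label{sec:involutive}

In this section we work in $\Sa(\g)$ with the Kostant--Kirillov bracket. All results apply to $S=\Sa(\gr\g)$ as well. The main tool is a sequence of subspaces $V_n$ which records the new equations that a prime ideal imposes in filtration degree $n$.

\begin{notation}\label{not:V}
Let $R_n=\Sa(\g_{\le n})$. For $n\ge1$ and $f\in R_n$, let $\ell_n(f)$ be the image of the differential $df\in R_n\otimes\g_{\le n}$ in $R_n\otimes\gr_n\g$. Using $\rho_n$, we regard $\ell_n(f)$ as an element of $R_n^s$.

For a prime $\p$ of $\Sa(\g)$, put $\p_n=\p\cap R_n$, $F_n=\Frac(R_n/\p_n)$ and $F=\bigcup_n F_n$. Let $V_n\subseteq F^s$ be the $F$-span of the images of the $\ell_n(f)$ with $f\in\p_n$.
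\end{notation}

\begin{lemma}\label{lem:leading}
Let $m,n\ge1$.
\begin{enumerate}
\item If $f\in R_m$ and $g\in R_n$, then $\{f,g\}\in R_{m+n-1}\cdot\g_{\le m+n}$ and
\[
\ell_{m+n}(\{f,g\})=(n-m)\,\ell_m(f)\,\ell_n(g).
\]
\item $\dim V_n=\dim\gr_n\g-\trdeg(F_n/F_{n-1})=\hgt\p_n-\hgt\p_{n-1}$.
\item If $\p$ is involutive and $m\ne n$, then $V_mV_n\subseteq V_{m+n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis $(y_i)$ of $\g$ adapted to the filtration. We have
\[
\{f,g\}=\sum_{i,j}\frac{\del f}{\del y_i}\frac{\del g}{\del y_j}[y_i,y_j],
\]
and the derivatives lie in $R_{\max(m,n)}\subseteq R_{m+n-1}$. This gives (1), and (3) follows. For (2), note that $(F\otimes\gr_n\g)/V_n=F\otimes_{F_n}\Omega_{F_n/F_{n-1}}$. In characteristic $0$ this space has dimension $\trdeg(F_n/F_{n-1})$.
\end{proof}

\subsection{Primes of finite height}

\begin{theorem}\label{theo:height}
An involutive prime $\p$ of $\Sa(\g)$ of finite height has height at most $h$.
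\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:comm}(1) and~\ref{lem:leading}(2), we have $\hgt\p=\hgt\p_0+\sum_{n\ge1}\dim V_n$. In particular $V_n=0$ for large $n$. Suppose that the $i$-th coordinate of $F^s$ is nonzero on both $V_m$ and $V_n$, where $m<n$, and take $n$ maximal. By Lemma~\ref{lem:leading}(3) it is nonzero on $V_{m+n}$, a contradiction. So each coordinate is nonzero on at most one $V_n$, and $\sum\dim V_n\le s$. Finally, $\hgt\p_0\le\dim\g_{\le0}$.
\end{proof}

\subsection{A basis theorem}

We now allow infinite height. This subsection is not used in later sections.

\begin{proposition}\label{prop:generic}
Let $\p$ be an involutive prime of $\Sa(\g)$. There are a finite set $\Phi\subseteq\p$ and an element $a\notin\p$ such that the ideal $\p[a^{-1}]$ is generated by $\Phi$ and its iterated Poisson brackets.
\end{proposition}

\begin{proof}
Discard the coordinates of $F^s$ which vanish on every $V_n$, and let $s'$ be the number that remain. For each $i\le s'$, choose $f_i\in\p_{n_i}$ such that $v_i=\ell_{n_i}(f_i)$ has nonzero $i$-th coordinate in $F$. Then $F[t]^{s'}$ is a finitely generated module over the Noetherian ring $B=F[v_1t^{n_1},\dots,v_{s'}t^{n_{s'}}]$. Fix $n_0\in\NN$ with $n_0\ge n_i$ for all $i$. By Lemma~\ref{lem:leading}(3), $\bigoplus_{n>n_0}V_nt^n$ is a $B$-submodule. It is therefore generated by finitely many elements $\ell_{m_j}(g_j)t^{m_j}$, with $g_j\in\p_{m_j}$ and $m_j>n_0$.

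Fix $m$ at least as large as $n_0$ and all $m_j$. Let $R=(R_m/\p_m)[a^{-1}]$, where $a\in R_m\setminus\p$ is chosen so that the $i$-th coordinate of each $v_i$ is a unit. Then $R[t]^{s'}$ is finitely generated over $B'=R[v_1t^{n_1},\dots,v_{s'}t^{n_{s'}}]$. Let $\bigoplus V'_nt^n$ be the $B'$-submodule generated by the $\ell_{m_j}(g_j)t^{m_j}$. By generic freeness \cite[Theorem 14.4]{Eis95}, we may replace $a$ by a multiple so that the quotient is free over $R$. Then each $V'_n$ is a direct summand of $R^{s}$.

Let $n>m$. The module $V'_n$ has rank $\dim V_n$. By Lemma~\ref{lem:leading}(1), it is spanned by the vectors $\ell_n(g)$, where $g$ runs over the brackets
\begin{equation}\label{eq:brackets}
g=\{f_{i_1},\{\dots,\{f_{i_k},g_j\}\dots\}\},\qquad n_{i_1}+\dots+n_{i_k}+m_j=n .
\end{equation}
In particular, $V_n'$ is a direct summand of $R\otimes\gr_n\g$.

Let $T=(R_{n-1}/\p_{n-1})[a^{-1}]$. Then $T'=(R_n/\p_{n-1}R_n)[a^{-1}]$ is a polynomial ring over $T$ in $\dim\gr_n\g$ variables. The elements \eqref{eq:brackets} have degree at most one in these variables. Their $T$-span $Z$ lies in the image of $\p_n[a^{-1}]$, so $Z\cap T=0$. Thus taking linear parts maps $Z$ isomorphically onto the direct summand $T\otimes_RV'_n$. It follows that $T'/ZT'$ is the symmetric algebra of a projective $T$-module of rank $\dim\gr_n\g-\dim V_n$. This is a domain. It surjects onto the domain $(R_n/\p_n)[a^{-1}]$, which contains $T$ and has the same transcendence degree over $T$ by Lemma~\ref{lem:leading}(2). So the surjection is an isomorphism.

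Hence $\p_n[a^{-1}]$ is generated by $\p_{n-1}$ and the elements \eqref{eq:brackets}. By induction on $n$, we may take $\Phi$ to consist of the $f_i$, the $g_j$ and finitely many generators of $\p_m$.
\end{proof}

The remaining step follows the classical proof of the Ritt--Raudenbush theorem, as does \cite{LS23}.

\begin{theorem}\label{theo:basis}
The radical involutive ideals of $\Sa(\g)$ satisfy ACC.
\end{theorem}

\begin{proof}
Let $\p$ be a minimal prime over a radical involutive ideal $J$, and let $f,g\in\p$. There is $a\notin\p$ with $af,ag\in J$, and $\{af,ag\}\equiv a^2\{f,g\}$ modulo $\p$. So $\p$ is involutive. Therefore the smallest radical involutive ideal $\langle\Phi\rangle$ containing a set $\Phi$ is the intersection of the involutive primes containing $\Phi$. It is also the union of the $\langle\Phi'\rangle$ with $\Phi'\subseteq\Phi$ finite.

Suppose that ACC fails. By Zorn's lemma there is a radical involutive ideal $\p$ which is maximal among those not of the form $\langle\Phi\rangle$ with $\Phi$ finite. For each $f\notin\p$ there is then a finite set $\Phi_f\subseteq\p$ with $\p\subseteq\langle\Phi_f,f\rangle$. If $fg\in\p$ with $f,g\notin\p$, then every involutive prime containing $\Phi_f\cup\Phi_g\cup\{fg\}$ contains $\p$, which is impossible. So $\p$ is prime.

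Take $\Phi$ and $a$ from Proposition~\ref{prop:generic}, and let $\q$ be an involutive prime containing $\Phi\cup\Phi_a$. If $a\in\q$, then $\p\subseteq\q$ by the choice of $\Phi_a$. If $a\notin\q$, then $\p\subseteq\q$ by the proposition. Hence $\p=\langle\Phi\cup\Phi_a\rangle$, a contradiction.
\end{proof}

Since $\gr I$ is involutive for every left ideal $I$, we obtain the following.

\begin{corollary}
The left ideals $I$ of $U$ for which $\gr I$ is radical satisfy ACC. This holds for the filtration of Notation~\ref{not:U} and for the usual PBW filtration. \qed
\end{corollary}

\section{The growth of modules}\label{sec:growth}

In this section we prove Theorem~\ref{theo:B}. We first show that the growth of an $S$-module is controlled by the primes of finite height, even when the module is not finitely presented.

\begin{proposition}\label{prop:hilbert}
We have $\log H(n)\sim2\sqrt{\gamma n}$ and $H(n+1)/H(n)\to1$. Let $Y$ be a graded subquotient of a finitely generated graded free $S$-module, and let $\kappa=\codim Y$.
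\begin{enumerate}
\item If $\kappa<\infty$, then $H_Y(n)/H(n)\sim\mu(\gamma/n)^{\kappa/2}$ for a positive integer $\mu$.
\item If $\kappa=\infty$, then $H_Y(n)/H(n)=O(n^{-r})$ for every $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
The series $\sum H(n)q^n$ is $P(q)^s$ times a nonzero rational function. So the first two statements follow from Theorem~\ref{theo:ingham}.

Let $\q$ be a homogeneous prime of finite height $\kappa$. By Lemma~\ref{lem:comm}(1) and the Hilbert--Serre theorem,
\[
\sum_n H_{S/\q}(n)q^n=(1-q)^\kappa f(q)\sum_n H(n)q^n,\qquad f\in\ZZ[q],\quad f(1)>0.
\]
Theorem~\ref{theo:ingham} gives (1) for $S/\q$, with $\mu=f(1)$. Shifting the grading does not change this asymptotic formula. A nonzero homogeneous ideal of $S/\q$ contains a shift of $S/\q$, so it satisfies the same formula. By Lemma~\ref{lem:comm}(2), every nonzero graded submodule of a finitely presented graded module has finite codimension and satisfies (1).

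Now let $Y=J'/J$. Given $r$, choose a finitely generated graded $J_0\subseteq J$ with $\codim(J/J_0)>r$. Then $H_Y=H_{J'/J_0}-H_{J/J_0}$, and the previous paragraph applies to each nonzero term. If $\kappa<\infty$, take $r=\kappa$. Then $\codim(J'/J_0)=\kappa$, and (1) follows. If $\kappa=\infty$, then $\codim(J'/J_0)>r$, so $H_Y(n)/H(n)=O(n^{-r/2})$ for every $r$.
\end{proof}

\begin{theorem}\label{theo:gap}
Let $M$ be a $U$-module generated by a finite-dimensional subspace $M_0$. Filter $M$ by the spaces $U_nM_0$, and let $\kappa=\codim\gr M$. Either $\kappa=\infty$ and $\dim U_nM_0/H(n)=O(n^{-r})$ for all $r$, or $\kappa\le h$ and
\[
\dim U_nM_0/H(n)\sim\mu(\gamma/n)^{\kappa/2}
\]
for a positive integer $\mu$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:hilbert}, it remains to show that $\kappa\le h$ if $\kappa$ is finite. Choose $\p$ of height $\kappa$ with $(\gr M)_\p\neq0$. This module has finite length over the Noetherian local ring $S_\p$.

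Form the Rees ring $\widetilde U=\bigoplus U_n\varepsilon^n$ and the Rees module $\widetilde M=\bigoplus U_nM_0\varepsilon^n$. Put $B_0=\widetilde U/\varepsilon^2\widetilde U$ and $N_0=\widetilde M/\varepsilon^2\widetilde M$. Multiplication by $\varepsilon$ gives exact sequences
\[
0\to S\to B_0\to S\to0,\qquad 0\to\gr M\to N_0\to\gr M\to0.
\]
Let $\Sigma\subseteq B_0$ be the preimage of $S\setminus\p$. Its elements are regular because $S$ is a domain. For $w\in\Sigma$ and $b\in B_0$ we have $[w,[w,b]]=0$, that is,
\[
w^2b=(2wb-bw)w,\qquad bw^2=w(2bw-wb).
\]
So $\Sigma$ is an Ore set. Put $B=\Sigma^{-1}B_0$ and $N=\Sigma^{-1}N_0$. Localizing the two exact sequences shows that $B$ and $N$ satisfy the hypotheses of Theorem~\ref{theo:gabber}, with $\overline B=S_\p$ and $N/\varepsilon N=(\gr M)_\p$. Thus $\p S_\p$ is involutive, and so is $\p$. By Theorem~\ref{theo:height}, applied to $\gr\g$, we have $\kappa\le h$.
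\end{proof}

Any finite-dimensional subspace of $M$ lies in some $U_dM_0$. Hence $\kappa$ and $\mu$ do not depend on $M_0$, and $\kappa$ cannot decrease on passing to a quotient or to a finitely generated submodule. Moreover, $\kappa$ is the minimum of its values on the cyclic submodules of $M$.

\begin{definition}
For a finitely generated $U$-module $M$, we call $\kappa$ the \emph{codimension} of $M$. For an arbitrary $U$-module, put $\codim M=\min_{v\in M}\codim Uv$. We call $M$ \emph{negligible} if $\codim M=\infty$.
\end{definition}

By Theorem~\ref{theo:gap}, this agrees with the definition in the introduction, and \emph{a module of codimension greater than $h$ is negligible}.

\begin{example}
The spans of $\emptyset$, $\{e_0\}$, $\{e_0,e_1\}$ and $\{e_{-1},e_0,e_1\}$ are Lie subalgebras $\mathfrak h$ of $\A_c$. By the PBW theorem, $\A_c/\A_c\mathfrak h$ has codimension $\dim\mathfrak h$. So the bound $3$ is attained. On the other hand, if $u,v\in U=\Ua(W_{\ge1})$ have coprime symbols, then $U/(Uu+Uv)$ is negligible.
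\end{example}

Growth rates need not behave well in extensions. The next lemma shows that codimension does.

\begin{lemma}\label{lem:serre}
Let $M$ be a $U$-module and $r\in\NN$.
\begin{enumerate}
\item We have $\codim M>r$ if and only if, for every $v\in M$ and every prime $\p$ of $S$ of height at most $r$, there is a nonzero $u\in U$ with $\sigma(u)\notin\p$ and $uv=0$.
\item If $N\subseteq M$, then $\codim M=\min(\codim N,\codim M/N)$. Thus negligible modules form a Serre subcategory, which is closed under direct sums.
\item Let $N\subseteq N'\subseteq U^m$, and give $X=N'/N$ the induced filtration, so that $\gr X=\gr N'/\gr N$. Then $\codim X=\codim\gr X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This holds because $\codim Uv=\codim(S/\gr\Ann v)$.

(2) Suppose that $N$ and $M/N$ have codimension greater than $r$. Given $v$ and $\p$ as in (1), choose $u$ and $u'$ with symbols outside $\p$ such that $uv\in N$ and $u'uv=0$. Then $\sigma(u'u)=\sigma(u')\sigma(u)\notin\p$, so $\codim M>r$. The converse is clear from (1).

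(3) If $uv=0$, then $\sigma(u)$ kills the symbol of $v$. So $\codim X>r$ implies $\codim\gr X>r$, by (1). Conversely, suppose that $\codim\gr X>r$ and that $v\in X$ has degree $d$. By Proposition~\ref{prop:hilbert},
\[
\dim U_nv\le H_{\gr X}(n+d)=O\big(n^{-(r+1)/2}H(n)\big).
\]
Hence $\codim Uv>r$ by Theorem~\ref{theo:gap}.
\end{proof}

\section{The ascending chain condition}\label{sec:acc}

We can now prove the main theorem. Let $\mathcal Q$ be the quotient of the category of $U$-modules by the negligible modules. A chain of subobjects of the image of $M$ in $\mathcal Q$ lifts to a chain of submodules of $M$. Submodules $N\subseteq N'$ have the same image exactly when $N'/N$ is negligible. Krull dimension is meant in the sense of Gabriel and Rentschler, and the zero object has Krull dimension $-1$.

\begin{theorem}\label{theo:main}
Let $M$ be a finitely generated $U$-module. Every submodule $N\subseteq M$ contains a finitely generated submodule $N_0$ such that $N/N_0$ is negligible. The image of $M$ in $\mathcal Q$ is Noetherian, of Krull dimension at most $h$.
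\end{theorem}

\begin{proof}
We may assume that $M=U^m$. By Lemma~\ref{lem:comm}(3), there is a finitely generated graded submodule $J_0\subseteq\gr N$ with $\codim(\gr N/J_0)>h$. Let $N_0\subseteq N$ be generated by lifts of its homogeneous generators. Then $\gr N/\gr N_0$ is a quotient of $\gr N/J_0$. By Lemma~\ref{lem:serre}(3) we have $\codim N/N_0>h$, so $N/N_0$ is negligible. Applying this to the union of an ascending chain shows that $M$ is Noetherian in $\mathcal Q$.

Next we claim that a subquotient $X$ of $M$ with $\codim X\ge\kappa$ has Krull dimension at most $h-\kappa$ in $\mathcal Q$, for $0\le\kappa\le h+1$. We use descending induction on $\kappa$. If $\kappa=h+1$, then $X$ is negligible. Let $\kappa\le h$, and let $X\supseteq X^1\supseteq X^2\supseteq\cdots$ be a chain of submodules, with the induced filtrations. The numbers
\[
\sum_{\hgt\p=\kappa}\operatorname{length}\,(\gr X^i)_\p
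\]
are finite by Lemmas~\ref{lem:serre}(3) and~\ref{lem:comm}(4). They are weakly decreasing in $i$, hence eventually constant. So $\codim(\gr X^i/\gr X^{i+1})>\kappa$ for large $i$. By Lemma~\ref{lem:serre}(3) and induction, these factors $X^i/X^{i+1}$ have Krull dimension at most $h-\kappa-1$. This proves the claim, and the case $\kappa=0$ finishes the proof.
\end{proof}

The algebra $U^{\mathrm{op}}$ is also of the form in Notation~\ref{not:U}, so the theorem holds for right modules too. The next result shows that it fails if one only discards modules that are smaller than $U$ by a fixed power.

\begin{proposition}\label{prop:sharp}
Let $U=\A_c$ and $\epsilon>0$. There is an infinite ascending chain of left ideals of $U$ in which each factor contains an element $v$ with $\dim U_nv\ge H(n)^{1-\epsilon}$ for all large $n$.
\end{proposition}

\begin{proof}
For $d\ge2$, the span $\mathfrak h$ of $e_d,e_{2d},\dots$ is isomorphic to $W_{\ge1}$. By \cite[Theorem 0.5]{SW14}, $\Ua(\mathfrak h)$ has a chain of left ideals $I_1\subsetneq I_2\subsetneq\cdots$. The ordered monomials in the $e_i\notin\mathfrak h$ form a basis of $U$ as a right $\Ua(\mathfrak h)$-module. So $UI_{j+1}/UI_j\cong U\otimes_{\Ua(\mathfrak h)}(I_{j+1}/I_j)$. For nonzero $v\in I_{j+1}/I_j$, the dimension of $U_nv$ is at least the number of these monomials of degree at most $n$.

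The omitted variables have degrees $dk+1$ with $k\ge1$. Omitting the variables $e_{dk-1}$, of degrees $dk$, instead can only lower the count. Hence $\dim U_nv\ge b_n$, where $\sum b_nq^n=P(q)^2/P(q^d)$. By Theorem~\ref{theo:ingham},
\[
\log b_n/\log H(n)\to\sqrt{1-1/(2d)}.
\]
It remains to take $d$ large.
\end{proof}

\section{The enveloping division ring}\label{sec:division}

In this section $U$ is defined over $\kk$, and $U_K=U\otimes_\kk K$. For nonzero $a,b\in U_d$ and large $n$, the sum $U_na+U_nb\subseteq U_{n+d}$ cannot be direct, because $H(n+d)/H(n)\to1$. The same holds on the other side. So $U$ has a quotient division ring $D$, and $D\otimes K$ is the Ore localization of $U_K$ at $U\setminus\{0\}$. We show that this localization removes the error term in Theorem~\ref{theo:main}.

\begin{lemma}\label{lem:torsion}
Let $K$ be a finitely generated field extension of $\kk$. Every element $v$ of a negligible $U_K$-module is killed by a nonzero element of $U$.
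\end{lemma}

\begin{proof}
Let $r=\trdeg(K/\kk)$ and $S_K=S\otimes K$. By Lemma~\ref{lem:comm}(3), $\gr\Ann_{U_K}v$ contains a finitely generated homogeneous ideal $J$ with $\codim(S_K/J)>4r$. It is generated by a lexicographic Gr\"obner basis of monic homogeneous polynomials $g_1,\dots,g_p\in K[y_1,\dots,y_m]$. Give $y_1,\dots,y_m$ positive integer weights so that the leading monomial of each $g_i$ has larger weight than its other monomials. Give the remaining variables weight $0$.

Lift the $y_i$ to elements $Y_i\in U$. The ordered monomials $Y^\alpha$ of degree at most $n$ form a $\kk$-basis of $U_n$. Choose $u_i\in\Ann_{U_K}v$ with $\sigma(u_i)=g_i$. Let $\Lambda\subseteq K$ be the $\kk$-span of $1$ and the coefficients of the $u_i$ in the basis $(Y^\alpha)$.

Call $\alpha$ \emph{standard} if $y^\alpha$ is not divisible by the leading monomial of any $g_i$. If $\alpha$ is not standard, a relation $Y^\beta u_iv=0$ expresses $Y^\alpha v$ as a sum of terms in spaces $\Lambda Y^{\alpha'}v$. Here $\alpha'$ has smaller degree than $\alpha$, or the same degree and smaller weight. On monomials of degree at most $n$, the pair (degree, weight) takes at most $Cn^2$ values, for an integer $C$ independent of $n\ge1$. Therefore
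\[
U_nv\subseteq\sum_{\alpha\text{ standard},\ \deg\alpha\le n}\Lambda^{Cn^2}\,Y^\alpha v .
\]
We have $\dim_\kk\Lambda^j=O(j^r)$. The number of summands is $H_{S_K/J}(n)$, which is $O(n^{-2r-1/2}H(n))$ by Proposition~\ref{prop:hilbert}. Hence $\dim_\kk U_nv=O(n^{-1/2}H(n))$. This is less than $\dim_\kk U_n$ for large $n$.
\end{proof}

\begin{theorem}\label{theo:stable}
For every field $K\supseteq\kk$, the ring $D\otimes K$ is Noetherian, of Krull dimension at most $h$ on each side.
\end{theorem}

\begin{proof}
Let $I\subseteq I'$ be left ideals of $U_K$ with $I'/I$ negligible. We claim that they generate the same left ideal of $D\otimes K$. By Theorem~\ref{theo:main} and Lemma~\ref{lem:serre}(2), there is a finitely generated $I_0\subseteq I$ with $I'/I_0$ negligible. Let $a\in I'$. Choose a subfield $K_0\subseteq K$, finitely generated over $\kk$, over which $a$ and the generators of $I_0$ are defined. Let $v$ be the class of $a$ in the quotient of $U_{K_0}$ by the left ideal with these generators. Then $K\otimes_{K_0}U_{K_0}v$ is a submodule of $I'/I_0$, so $U_{K_0}v$ is negligible. By Lemma~\ref{lem:torsion}, $ua\in I_0$ for some nonzero $u\in U$. This proves the claim.

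Thus intersecting with $U_K$ and passing to $\mathcal Q$ preserves strict inclusions of left ideals of $D\otimes K$. Now apply Theorem~\ref{theo:main} to $U_K$, and then to $U_K^{\mathrm{op}}$.
\end{proof}

We pass to subfields by the method of Resco \cite{Res79} and Resco--Small--Wadsworth \cite{RSW79}.

\begin{corollary}\label{cor:subfields}
Every subfield $F\supseteq\kk$ of a matrix ring $M_n(D)$ is finitely generated over $\kk$, and $\trdeg(F/\kk)\le h$.
\end{corollary}

\begin{proof}
The ring $M_n(D\otimes F)$ is free as a right module over $F\otimes F$. So $F\otimes F$ is Noetherian, of Krull dimension at most $h$. The map $F'\mapsto\ker(F\otimes F\to F\otimes_{F'}F)$ is strictly increasing on intermediate fields. Hence $F$ is finitely generated. For the second statement we may assume that $F$ is purely transcendental of degree $r$. Then the kernel of $F\otimes F\to F$ is a prime of height $r$, so $r\le h$.
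\end{proof}

By a \emph{Weyl skew field} we mean the quotient division ring of a Weyl algebra $A_n(K)$, where $0\le n\le\infty$ and $K\supseteq\kk$ is a field.

\begin{corollary}\label{cor:GK}
Let $\g$ be as in Example~\ref{ex:curve}. Then $D\otimes D^{\mathrm{op}}$ is not Noetherian, and $D$ is not isomorphic as a $\kk$-algebra to a Weyl skew field.
\end{corollary}

\begin{proof}
For a $\g$-module $V$, the diagonal action makes $V\otimes D$ a $(U,D)$-bimodule. By the PBW theorem, $V\otimes U$ is a free left $U$-module. So $V\otimes D=\bigcup_uV\otimes Uu^{-1}$ is torsion-free. Hence
\[
T(V)=D\otimes_U(V\otimes D)
\]
is an exact functor to $D$-bimodules which kills no nonzero module. Since $xv\otimes1=x(v\otimes1)-(v\otimes1)x$ for $x\in\g$, the bimodule $T(\Ua(\g))$ is cyclic. It is not Noetherian, because $\Ua(\g)$ is not \cite{SW14,BI26}.

If $D=\Frac A_n(K)$, then Corollary~\ref{cor:subfields} shows that $n$ is finite and $K$ is finitely generated. Then $D\otimes D^{\mathrm{op}}$ is a localization of the Noetherian ring $A_{2n}(K\otimes K)$, a contradiction.
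\end{proof}

\section{Homomorphisms and further questions}\label{sec:hom}

We now classify the injective homomorphisms between the algebras $\A_c$. Write $x_n$ for the symbol of $e_n$. The \emph{weight} grading is the one in which $e_n$ and $x_n$ have weight $n$. As in Dixmier's work on the Weyl algebra \cite{Dix68}, we begin by varying the filtration.

\begin{lemma}\label{lem:locfin}
Let $u\in\A_c$. Suppose that $\ad u$ acts locally finitely on a subalgebra $B$ of infinite Gelfand--Kirillov dimension. Then $u\in\Ua(W_{\ge0})$ or $u\in\Ua(W_{\le0})$.
\end{lemma}

\begin{proof}
For real $\alpha,\beta>0$, filter $\A_c$ by $\deg e_n=1+\alpha n$ and $\deg e_{-n}=1+\beta n$ for $n\ge0$. The terms of this filtration are finite-dimensional, and commutators lower degrees by at least $1$. The resulting bracket of degree $-1$ on $\kk[x_n:n\in\ZZ]$ is $\{x_m,x_n\}=(n-m)x_{m+n}$ if $mn\ge0$, and $0$ otherwise.

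Suppose that the PBW expansion of $u$ involves both positive and negative indices. Fix a number $T$ greater than twice the length of each of its monomials, and let $\alpha+\beta=T$. Then no monomial of top degree in $u$ is a power of $e_0$. The set of $\beta\in(0,T)$ for which $\sigma(u)$ involves a positive index is closed and contains all small $\beta$. The corresponding set for negative indices is closed and contains all $\beta$ near $T$. These two sets cover $(0,T)$, so they meet. We may therefore assume that $\sigma(u)$ has largest index $b>0$ and smallest index $-a<0$.

Let $0\neq v\in B$, and suppose that $\sigma(v)$ has largest index $N>b$. Then $\{\sigma(u),\sigma(v)\}$ has largest index $N+b$, since the coefficient of $x_{N+b}$ is
\[
(N-b)\frac{\del\sigma(u)}{\del x_b}\frac{\del\sigma(v)}{\del x_N}\ne0.
\]
Inductively, the symbol of $(\ad u)^jv$ has largest index $N+jb$. This contradicts local finiteness. The same argument applies to negative indices. So $\gr B\subseteq\kk[x_{-a},\dots,x_b]$, and $B$ has finite Gelfand--Kirillov dimension, a contradiction.
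\end{proof}

The next lemma concerns the usual bracket on $\Sa(W)$, for which $\{x_m,x_n\}=(n-m)x_{m+n}$ for all $m$ and $n$.

\begin{lemma}\label{lem:noncommute}
Let $f\in\Sa(W_{\ge0})$ and $g\in\Sa(W_{\le0})$ be nonzero, and homogeneous both as polynomials and for the weight. If their weights are $m>0$ and $-m'<0$, then $\{g,f\}\ne0$.
\end{lemma}

\begin{proof}
Put $\delta=\{g,\cdot\}$ and $g_j=\del g/\del x_{-j}$. Then
\[
\delta(x_i)=\sum_{j\ge0}(i+j)g_jx_{i-j},\qquad\delta(x_0)=m'g.
\]
Suppose that $\delta f=0$. Order the monomials in $x_1,x_2,\dots$ lexicographically, comparing higher variables first. Let $a\nu$ be the leading term of $f$, where $a\in\kk[x_0]$ and $\nu$ is such a monomial. The coefficient of $\nu$ in $\delta f$ is $m\,ag_0+m'a'g$, where $a'=da/dx_0$. Its top coefficient in $x_0$ shows that $m\deg_{x_0}g+m'\deg a=0$. So $g$ does not involve $x_0$. By symmetry, neither does $f$. In particular, $\delta(x_i)$ involves only variables of index less than $i$ when $i\ge1$.

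Let $x_N$ be the lowest variable in $\nu$, and let $r\ge1$ be its exponent. Now regard $f$ and $\delta f$ as polynomials in $x_N,x_{N+1},\dots$, with coefficients in the lower variables. In $f$, the coefficient of $\nu$ is the constant $a$. The coefficient of the next monomial $\nu/x_N$ is linear of weight $N$ in $x_1,\dots,x_{N-1}$, so it is zero. Hence the coefficient of $\nu/x_N$ in $\delta f$ is $ar\,\delta(x_N)$, and $\delta(x_N)=0$.

Let $j$ be minimal with $g_j\ne0$. The variable $x_{N-j}$ does not occur in $g$. So its coefficient in $\delta(x_N)$ is $(N+j)g_j\ne0$, a contradiction.
\end{proof}

\begin{theorem}\label{theo:hom}
The injective homomorphisms $\varphi:\A_c\to\A_{c'}$ are exactly the maps
\[
e_n\mapsto d^{-1}\lambda^ne_{dn}+\delta_{n,0}(d^{-1}-d)c',
\]
where $\lambda\in\kk^\times$, $d\in\ZZ\setminus\{0\}$ and $c=dc'$.
\end{theorem}

\begin{proof}
Put $E_n=\varphi(e_n)$, and let $n\ne0$. The subalgebra generated by the $E_{jn}$ with $j\le1$ contains a copy of $\Ua(W_{\ge1})$, so it has infinite Gelfand--Kirillov dimension. Every element of the plane $\kk E_0+\kk E_n$ acts locally finitely on it. By Lemma~\ref{lem:locfin}, this plane lies in $\Ua(W_{\ge0})\cup\Ua(W_{\le0})$, and hence in one of these two subspaces.

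The algebra $\Ua(W_{\ge0})$ is $\NN$-graded and its weight $0$ part is commutative. So it has no nonzero perfect Lie subalgebra, and neither does $\Ua(W_{\le0})$. Since $E_n$ and $E_{-n}$ generate a copy of $\mathfrak{sl}_2$, the planes for $n$ and $-n$ lie on opposite sides. In particular $E_0=p(e_0)$ for a polynomial $p$.

If $y$ has weight $d$, then $[E_0,y]=(p(e_0)-p(e_0-d))y$. Apply this to a nonzero homogeneous component of $E_1$. We get $p(e_0)-p(e_0-d)=1$, so $d\neq0$ and $E_0=d^{-1}e_0+b$ with $b\in\kk$. Consequently $E_n$ is homogeneous of weight $dn$.

Let $f$ and $g$ be the symbols of $E_n$ and $E_{-n}$ for the usual PBW filtration. By Lemma~\ref{lem:noncommute}, $[E_n,E_{-n}]$ has order $\deg f+\deg g-1$. But it equals $-2nE_0$ plus a scalar, so it has order $1$. Thus $f$ and $g$ are linear, and $E_n=d^{-1}\lambda_ne_{dn}$ with $\lambda_n\in\kk^\times$.

Put $\lambda_0=1$. The defining relations of $\A_c$ are now equivalent to $\lambda_m\lambda_n=\lambda_{m+n}$ for $m\ne n$, together with
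\[
(dm^3-d^{-1}m)c'=(m^3-m)c-mb\qquad\text{for all }m.
\]
These hold exactly when $\lambda_n=\lambda_1^n$, $c=dc'$ and $b=(d^{-1}-d)c'$. The resulting maps are injective by the PBW theorem.
\end{proof}

\begin{corollary}\label{cor:dixmier}
If $c\ne0$, every endomorphism of $\A_c$ is an automorphism $e_n\mapsto\lambda^ne_n$. The automorphism group of $\Ua(W)$ is $\kk^\times\rtimes\ZZ/2\ZZ$.
\end{corollary}

\begin{proof}
For $c\ne0$ the algebra $\A_c$ is simple by the main theorem of \cite{PT26}. So every endomorphism is injective, and $c=dc$ forces $d=1$. For $c=0$, a map in Theorem~\ref{theo:hom} is surjective exactly when $d=\pm1$.
\end{proof}

We close with three questions that our methods leave open. The first asks whether the gap in Theorem~\ref{theo:gap} is exponential. By Proposition~\ref{prop:sharp} and Theorem~\ref{theo:main}, the constant $\epsilon$ would have to depend on the module.

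\begin{question}
If $M=UM_0$ is finitely generated and negligible, is $\dim U_nM_0=O(H(n)^{1-\epsilon})$ for some $\epsilon>0$?
\end{question}

\begin{question}
Is $\sqrt{\gr I}$ involutive for every left ideal $I$ of $\A_c$?
\end{question}

Theorem~\ref{theo:gabber} only reaches the components of finite codimension. With Theorem~\ref{theo:basis}, a positive answer would give the descending chain condition for all characteristic varieties.

Finally, the quotient division ring of $\A_c$ contains the field $\kk(e_0,e_{-1}e_1)$, of transcendence degree $2$.

\begin{question}
Does it contain a subfield of transcendence degree $3$?
\end{question}

\end{document}
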